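# Tight Bounds on Lattice Agreement

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lattice agreement is the decision problem behind linearizable snapshots. The best known algorithms take $O(\log f)$ rounds for $f$ failures, and no superconstant lower bound has been known. In this paper, we determine the deterministic synchronous round complexity up to a constant factor, for all $f<n$ crashes and all $f<n/3$ Byzantine failures among $n$ processes. It is constant for $f\le n^{1-\varepsilon}$, it is $\Theta(\log n/\log\log n)$ when a constant fraction of the processes may fail, and it is $\Theta(\log n)$ for $f=n-1$. We also show that the asynchronous time complexity is $\Theta(\log n/\log\log n)$ for $\Omega(n)\le f<n/3$ crashes. In the algorithms, inputs receive interval timestamps, and a process cuts the timestamps only where the intervals are separated. The lower bound applies a Borsuk–Ulam theorem to cycles of executions.

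## 1 Introduction

A set of processes solves *lattice agreement* [2] if each process outputs a value that lies above its own input and below the join of all inputs, and any two outputs are comparable. Informally, the processes may see different numbers of inputs, but there is a single order in which they all see them. The problem was introduced to implement atomic snapshots [1], and it also yields linearizable replication of objects whose updates commute [14].

While consensus requires $f+1$ synchronous rounds to tolerate $f$ crashes, lattice agreement is much faster. Attiya, Herlihy and Rachman [2] solved it in $O(\log n)$ rounds. Later algorithms, built on the classifier tree of Attiya and Rachman [4], reach $O(\log f)$ for synchronous crashes [24], synchronous Byzantine failures [9, 22], asynchronous crashes [23] and, recently, asynchronous Byzantine failures [3]. Whether the logarithm is needed has remained open. Zheng and Garg [22] ask for either a faster algorithm or a lower bound, and observe that no lower bound was known even for crashes.

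This paper answers both parts of the question. Let

$$\lambda=\ln\frac{n}{n-f},\qquad R=R(n,f)=\frac{\ln n}{\ln\bigl(2+(\ln n)/\lambda\bigr)}.$$

We show that the synchronous round complexity of lattice agreement is $\Theta(R)$. For fixed $0<\varepsilon<1$, this gives the following.

| Failures | Best previous upper bound | Round complexity |
|---|---|---|
| $f\le n^{1-\varepsilon}$ | $O(\log f)$ | $\Theta(1)$ |
| $f=\lfloor\varepsilon n\rfloor$ | $O(\log n)$ | $\Theta(\log n/\log\log n)$ |
| $f\ge n-n^{1-\varepsilon}$ | $O(\log n)$ | $\Theta(\log n)$ |

We verify our snapshot object with the method by which Domínguez and Nanevski [13] verify the timestamped stack. They replace linearization points by axioms on two relations, *visibility* and *separability*, and they reduce interval timestamps, which are only partially ordered, to atomic ones. Our algorithms make a similar reduction: processes need only avoid separating two updates whose order is uncertain.

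We obtain the following contributions: (1) Lattice agreement and linearizable snapshots take $O(R)$ synchronous rounds under crashes, and lattice agreement takes $O(R)$ rounds under Byzantine failures (Theorems 4.3 and 4.4). (2) Asynchronous lattice agreement takes time $O(\log n/\log\log n)$ under $f<n/3$ crashes (Theorem 4.5). (3) Every synchronous algorithm needs more than $R/42$ rounds (Theorem 5.2). The bound transfers to Byzantine failures, to snapshots and to asynchronous time. It also shows that the $O(\log n)$ collects of Attiya and Rachman are necessary in shared memory (Corollary 5.3).

## 2 Lattice Agreement and its Models

There are $n\ge2$ deterministic processes, of which at most $f$ are faulty, where $1\le f<n$. Messages may have any size. Each process $p$ has an input $x_p$ in a join-semilattice. The outputs $y_p$ of the correct processes must satisfy:

- *Inclusion:* $x_p\le y_p$.
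- *Validity:* $y_p\le\bigsqcup_q x_q$.
- *Comparability:* $y_p\le y_q$ or $y_q\le y_p$.

Our algorithms work for every semilattice. Our lower bound needs only the *binary instances*, in which the lattice consists of the sets of processes and $x_p$ is either $\{p\}$ or $\emptyset$.

In the *synchronous crash* model, processes exchange messages in rounds. A process that crashes in a round reaches an arbitrary subset of the receivers in that round, and takes no further steps. In an $r$-round algorithm, every process that survives $r$ rounds has output by then.

In the *synchronous Byzantine* model, $f<n/3$, faulty processes behave arbitrarily, and there are no signatures. Following Di Luna et al. [9], inputs come from a set of allowed values. Validity then requires an output to lie below the join of the correct inputs and at most $f$ further allowed values.

In the *asynchronous* model, delays are arbitrary and a process may crash in the middle of a broadcast. An algorithm takes time $T$ if the correct processes output by time $T$ whenever they start at time $0$ and messages between them take at most one time unit. Processes may keep participating after they output.

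A *snapshot* object has two operations, update and scan. We let a scan return the set of all preceding updates, from which one can read off the customary vector of each process's latest value. Our lower bound uses only that vector.

## 3 Axiomatizing Snapshots by Visibility and Separability

### 3.1 Sequential Histories and Visibility

Let $u$ range over updates and $s$ over scans. We write $x\sqsubset y$ if $x$ returns before $y$ is invoked, and $\sqsubseteq$ for the reflexive closure. The *visibility* relation $u\lessdot s$ says that $s$ reflects $u$. A sequential history is legal exactly when there is a visibility relation such that:

- (S1) $u\sqsubset s\implies u\lessdot s$.
- (S2) $u\lessdot s\implies u\sqsubset s$.
- (S3) $s$ returns $\{u\mid u\lessdot s\}$.

### 3.2 Concurrent Histories and Separability

The recipe of [13] introduces a *separability* relation $x\ltimes y$, which says that $x$ must be linearized before $y$. It replaces a hypothesis $a\sqsubset b$ by the statement that $b$ is not separable before $a$. It also weakens (S2) to forbid dependences on the future. With ${\prec}={\lessdot}\cup{\ltimes}$, we obtain:

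- (V1) $\neg(s\ltimes u)\implies u\lessdot s$.
- (V2) $x\prec^+y\implies y\not\sqsubseteq x$.
- (V3) $s$ returns $\{u\mid u\lessdot s\}$.

The variables range over the completed operations of a finite history, together with the pending updates that some completed scan returns.

**Theorem 3.1.** *A history that admits relations satisfying (V1)–(V3) is linearizable.*

The proof is in Appendix A. Axiom (V2) excludes cycles $s\ltimes u\lessdot s'\ltimes u'\lessdot s$, so the sets visible to different scans are nested. This is comparability. The axioms impose no order on two updates unless some scan separates them, and our algorithms exploit this freedom.

## 4 Visibility and Separability from Interval Timestamps

### 4.1 Cuts and Their Invariants

Suppose first that all processes share a vector $\tau^*\in[0,1]^m$, which gives an *atomic timestamp* to each of $m$ items. The *cut* of $\tau^*$ at a threshold $\theta$ is $\{j\mid\tau^*(j)<\theta\}$. Cuts are nested, so each process could choose its own threshold. However, agreeing on $\tau^*$ requires consensus.

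We therefore let a process hold only a vector $\tau$ with $\|\tau-\tau^*\|\le\delta$. All norms in this paper are maximum norms. Item $j$ then has the *interval timestamp* $[\tau(j)-\delta,\tau(j)+\delta]$. A threshold *separates* $\tau$ at precision $\delta$ if it lies in none of these intervals. The next lemma reduces interval timestamps to atomic ones.

**Lemma 4.1.** *Every open interval of length greater than $2\delta m$ contains a separating threshold. At a separating threshold, $\tau$ and $\tau^*$ have the same cut.*

*Proof.* The $m$ intervals have total length $2\delta m$. Both $\tau(j)$ and $\tau^*(j)$ lie in the $j$-th interval, which is entirely on one side of the threshold. ∎

In the synchronous algorithms, the items are the $n$ inputs. Each correct process $p$ computes a vector $\tau_p\in[0,1]^n$ satisfying three invariants.

- (I1) *Timestamps are close.* $\|\tau_p-\tau_q\|\le n^{-3}$ for all correct $p,q$.
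- (I2) *One's own input is early.* $\tau_p(p)=0$.
- (I3) *Early inputs are known.* If $\tau_p(j)<1$, then $p$ holds an allowed value for $j$. All correct processes that hold a value for $j$ hold the same one, and it is $x_j$ unless $j$ is Byzantine.

The process picks a threshold in $(0,1)$ that separates $\tau_p$ at precision $n^{-3}$. It outputs the join of the values in its cut.

**Lemma 4.2.** *Under (I1)–(I3), these outputs solve lattice agreement.*

*Proof.* Take for $\tau^*$ the vector of any fixed correct process. As $2n\cdot n^{-3}<1$, Lemma 4.1 provides the thresholds and shows that the cuts are nested. Inclusion follows from (I2), and validity from (I3). ∎

### 4.2 Case: Crash Failures

Let $h=\lceil6R\rceil$. Process $p$ runs the following algorithm.

1. In the first round, broadcast $x_p$. Set $\tau_p(j)=0$ if $x_j$ was received, and $\tau_p(j)=1$ otherwise.
2. In each of the next $h$ rounds, broadcast $\tau_p$ and all known inputs. Replace $\tau_p$ by the average of the vectors received, including its own.
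3. Output as in Section 4.1.

A process that survives the first round was heard by everyone, which gives (I2). A coordinate drops below $1$ only when the corresponding input arrives, which gives (I3).

For (I1), let $a_t$ be the number of processes alive after $t$ averaging rounds. In averaging round $t$, every survivor gives weight at least $1/a_{t-1}$ to each of the $a_t$ survivors. The diameter of the set of vectors is therefore multiplied by at most
$$1-a_t/a_{t-1}\le\ln(a_{t-1}/a_t).$$
These logarithms sum to at most $\lambda$. By the inequality of arithmetic and geometric means, the final diameter is at most $(\lambda/h)^h$.

Put $\Lambda=(\ln n)/\lambda\ge1$ and $Y=2+\Lambda$, so that $Y^R=n$. Since $\Lambda\ge Y/3$ and $\ln Y\le\sqrt Y$, we have $h/\lambda\ge6\Lambda/\ln Y\ge\sqrt Y$. Hence
$$(\lambda/h)^h\le Y^{-3R}=n^{-3}.\tag{1}$$

**Theorem 4.3.** *Under $f<n$ synchronous crashes, lattice agreement is solvable in $1+\lceil6R\rceil$ rounds. There is also a linearizable snapshot object whose operations take at most twice as many rounds.*

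We have just proved the first claim. The snapshot object repeats the algorithm in epochs, and Appendix A verifies (V1)–(V3) for it. Note that $R\ge1/2$, because $\lambda\ge1/n$, so both bounds are $O(R)$.

### 4.3 Case: Byzantine Failures

The same invariants can be established against Byzantine processes. We replace broadcast by gradecast [16], and averaging by the approximate agreement of Ben-Or, Dolev and Hoch [6]. The details are in Appendix B.1.

**Theorem 4.4.** *Under $f<n/3$ synchronous Byzantine failures, lattice agreement is solvable in $3+9\lceil6R\rceil$ rounds.*

### 4.4 Case: Asynchrony

An asynchronous process can wait for only $n-f$ vectors, so an averaging step may shrink the diameter by just a constant factor. We use these steps as the ticks of a clock. If the clock ticks quickly, averaging finishes quickly. If it ticks slowly, then suitably chosen ticks can serve as timeouts for a synchronous algorithm.

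The processes do not know which ticks are suitable, so they try every choice in parallel. There are at most $\sqrt n$ choices for large $n$. Their results are merged by a recursive call on the set of choices, followed by Lemma 4.1. The details are in Appendix B.2.

**Theorem 4.5.** *Under $f<n/3$ asynchronous crashes, lattice agreement is solvable in time $O(\log n/\log\log n)$.*

## 5 A Matching Lower Bound

Suppose that the adversary crashes a $1/B$ fraction of the live processes in each of $r$ rounds. Fekete's argument for approximate agreement [15] then connects two input assignments by a short path of executions, in which neighbors look alike to some process. Such a path does no harm to lattice agreement, because the outputs can simply grow along it.

**Cycles of executions.** We instead divide the processes into $G$ groups and use a *cycle* of $N\approx(60B)^{r+1}$ executions. Around the cycle, the inputs of most groups are switched on and then off again. Outputs at neighboring positions are nested, so an output can change only if its size changes. The sizes must therefore oscillate around the cycle.

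**A sphere of cycles.** An algorithm can make the sizes oscillate on any one cycle. We build a family of cycles, indexed by a sphere of dimension about $N^2$, on which rotating a cycle is a symmetry. A Borsuk–Ulam theorem then finds a cycle on which the distribution of sizes does not oscillate, and this is a contradiction. The family costs the adversary about $rN^2$ additional groups, which is negligible when $N$ is a small power of $n$. Appendix C proves the resulting statement.

**Theorem 5.1.** *Let $r\ge1$ and $B\ge2$ be integers such that*
$$(60B)^{3r+4}\le n\qquad\text{and}\qquad n(1-1/B)^{r+2}\ge n-f.$$
*Then no $r$-round algorithm solves the binary instances under $f$ synchronous crashes.*

**Theorem 5.2.** *Every algorithm for the binary instances under $f$ synchronous crashes needs more than $R/42$ rounds.*

*Proof.* Suppose that $r$ rounds suffice. Without communication, a process with input $\{p\}$ must output $\{p\}$, so $r\ge1$. If $r>\ln n$, then $r>R$ and we are done. Otherwise let $B=1+\lceil(r+2)/\lambda\rceil$. Then
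$$(1-1/B)^{r+2}\ge e^{-(r+2)/(B-1)}\ge e^{-\lambda}=(n-f)/n.$$
With $\Lambda$ and $Y\ge3$ as in Section 4.2, we have $B\le2+3\Lambda\le3Y$, and so $60B\le Y^6$. Theorem 5.1 now gives $n<Y^{6(3r+4)}\le Y^{42r}$, that is, $r>R/42$. ∎

Appendix D transfers the bound to the other settings.

**Corollary 5.3.**

1. *Every linearizable snapshot object under $f$ synchronous crashes has an operation that takes more than $R/84$ rounds.*
2. *Synchronous Byzantine lattice agreement needs more than $R/42$ rounds when the allowed inputs are the singletons of an infinite set.*
3. *Asynchronous lattice agreement needs time more than $R/42$.*
4. *Consider wait-free algorithms that access atomic single-writer registers through writes and collects, where a collect reads all registers in an order that the algorithm does not control. Lattice agreement needs $\Omega(\log n)$ such operations by some process.*

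## 6 Discussion, Related and Future Work

**The role of visibility and separability.** The recipe of Section 3 and the proof of Theorem 3.1 follow Domínguez and Nanevski [13], and the reduction of interval timestamps to atomic ones resembles theirs. The stack they verify is due to Dodds, Haas and Kirsch [10]. There, the order on intervals is completed afterwards, using the order of the pops. Here, no process learns the completed order $\tau^*$, and each chooses its output so that the completion does not matter. The lower bound shares the view of outputs as nested visible sets, but its topological argument does not come from [13].

**Related algorithms.** Classifier algorithms [3, 4, 9, 22, 23, 24] perform a binary search on the size of the output, and gain one bit per phase. Averaging gains more when few processes fail in a round. Its analysis is classical [6, 12, 15], and we claim no novelty for it. Freitas, Kuznetsov and Tonkikh [17] also run one approximate agreement per process, in order to build common coins. Our additions are the passage from approximate timestamps to exactly nested outputs, and the asynchronous construction. The latter includes a standard common-core step [5].

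**Related lower bounds.** Bezerra, Freitas and Kuznetsov [7] prove that two message delays are needed in fault-free asynchronous runs. Topological round bounds are known for set agreement [8], but that task is unsolvable asynchronously, whereas lattice agreement is solvable. Our cycles are a symmetric version of Fekete's chains [15]. We move between cycles using shifted grids, a device from dimension theory [21].

**What remains open.** Our asynchronous bounds match for $n/\log^{O(1)}n\le f<n/3$. For $n/3\le f<n/2$, a factor of $\log\log n$ remains between our lower bound and the algorithm of [23]. We also leave open the asynchronous complexity for smaller $f$ and for Byzantine failures. We have not tried to optimize constants or message sizes.

## A Proof of Linearizability

*Proof of Theorem 3.1.* We first show that ${\prec}\cup{\sqsubset}$ is acyclic. Take a cycle with the fewest $\sqsubset$-edges. By (V2) and irreflexivity of $\sqsubset$, it has at least two, say $a\sqsubset b$ and $c\sqsubset d$. Since operations are time intervals, $a\sqsubset d$ or $c\sqsubset b$. Either edge shortcuts the cycle to one with fewer $\sqsubset$-edges, a contradiction.

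Extend the relation to a total order. If $u\lessdot s$, then $u$ precedes $s$. Otherwise $s\ltimes u$ by (V1), and $s$ precedes $u$. By (V3), the order is a linearization. ∎

*Proof of the snapshot claim in Theorem 4.3.* Divide time into epochs of $1+\lceil6R\rceil$ rounds, and run the algorithm of Section 4.2 in each. A process proposes the set of all updates it knows, including its own pending update. An operation waits for the next epoch to begin and returns at the end of that epoch. A scan $s$ returns its process's output $O(s)$.

Suppose that $j$ is in the cut of $p$ in some epoch. The whole interval of $j$ at $p$ lies below a threshold $\theta<1$. By (I1) and (I3), every survivor of the epoch knows the proposal of $j$. Consequently, each output is contained in all proposals and outputs of later epochs. In particular, all outputs are nested, and a completed update belongs to all outputs of later epochs.

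Let $u\lessdot s$ if $u\in O(s)$, and $s\ltimes u$ otherwise. Then (V1) and (V3) hold. Also $s\ltimes u\lessdot s'$ implies $O(s)\subsetneq O(s')$, by nesting. A $\prec$-path alternates between scans and updates, so (V2) has four cases.

- Case $s\prec^+s'$. Then $O(s)\subsetneq O(s')$, which excludes $s'\sqsubseteq s$.
- Case $s\prec^+u$. Then $u\notin O(s)$, which excludes $u\sqsubset s$.
- Case $u\prec^+s$. Then $u\in O(s)$, which excludes $s\sqsubset u$.
- Case $u\prec^+u'$. Some $O(s)$ contains $u$ but not $u'$, so $u\ne u'$. If $u'\sqsubset u$, then $s$ runs in a later epoch than $u'$, and $O(s)$ would contain $u'$.

Theorem 3.1 completes the proof. ∎

## B Proofs of the Remaining Upper Bounds

Throughout this appendix, $f<n/3$.

### B.1 Version: Byzantine Failures

Gradecast [16] takes three rounds. The sender sends a value, and every process echoes what it received. A process that sees $n-f$ echoes of one value then announces support for it. A process gives a value grade 2 on $n-f$ supports and grade 1 on $f+1$ supports. Otherwise the grade is 0. Among correct processes, gradecast guarantees that:

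- a correct sender's value receives grade 2;
- all positive grades are given to the same value;
- any two grades differ by at most 1.

The following protocol is that of [6], applied to vectors.

**Lemma B.1.** *For each $h\ge1$ there is a $3h$-round protocol with the following guarantee. If the correct processes start with vectors in $[0,1]^m$, then their final vectors differ by at most $(3f/(hn))^h$, and lie coordinatewise in the range of the correct starting vectors.*

*Proof.* In each of $h$ iterations, every process gradecasts its vector. A process refuses to echo for a sender to which it has ever given a grade below 2. Such a sender is faulty, so the guarantees of gradecast persist. Each process lists $n$ vectors, using zero for grade 0 or a malformed value. In each coordinate it discards the $f$ smallest and $f$ largest entries and averages the rest.

Call a sender *split* in an iteration if correct processes give it both grade 0 and grade 1. Then no correct process gives it grade 2, so none echoes for it again, and its grade is 0 from then on. The numbers $c_t$ of split senders therefore sum to at most $f$.

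In iteration $t$, two correct lists differ in at most $c_t$ positions. Fix a coordinate, and let $[a,b]$ be the range of the correct values. The retained entries lie in $[a,b]$, so clamping all entries to $[a,b]$ leaves the result unchanged. After clamping, changing one entry changes the retained sum by at most $b-a$. The diameter is thus multiplied by at most $c_t/(n-2f)\le3c_t/n$. The inequality of arithmetic and geometric means gives the bound. ∎

*Proof of Theorem 4.4.* Each process gradecasts its input, and values that are not allowed are ignored. Process $p$ holds the value of $j$ if its grade is positive. It starts with $\tau_p(j)=0$ if the grade is 2, and with $\tau_p(j)=1$ otherwise.

Run Lemma B.1 with $h=3\lceil6R\rceil$. Since $f/n\le\lambda$, inequality (1) gives (I1). The range guarantee gives (I2). If finally $\tau_p(j)<1$, then some correct process gave $j$ grade 2, so all correct processes hold the same value for $j$. This gives (I3), and Lemma 4.2 applies. ∎

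### B.2 Version: Asynchronous Crashes

All messages are broadcast and carry everything their sender knows. A process relays each message of the algorithm when it first learns of it. Hence, under unit delays, whatever a correct process knows at time $t$ is known to all correct processes by time $t+1$.

We first solve a weaker task. In *weak agreement on $[m]$*, processes join at arbitrary times with subsets of $[m]$ as inputs. However many processes stop, the following must hold:

- the outputs are nested;
- each output contains the intersection of all inputs;
- each element of an output belongs to an input known to the process that outputs it.

Time is counted from a moment $0$ by which all correct processes have joined.

**Lemma B.2.** *Weak agreement on $[m]$ is solvable in time $T(m)=O(\log m/\log\log m)$.*

*Proof.* Let $L=\lceil2\log_2m\rceil+3$ and $\delta=2^{-L}$. Let $h$ be least with $h^h\ge2^L$. A *label* is either $*$ or a sequence $b$ of integers $1\le b_1<\dots<b_{3h}\le L$. Since $h=\Theta(L/\log L)$, the number of labels is $k=1+\binom{L}{3h}=2^{o(L)}$. Thus $k\le\sqrt m$ whenever $m$ exceeds some constant $m_0$.

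A process starts with the vector that is $0$ on its input and $1$ elsewhere. It runs steps 1 and 2 in parallel, and keeps running them during steps 3 and 4.

1. *Clock.* In each of $L$ ticks, broadcast the current vector, wait for $n-f$ vectors of that tick, and average them. After tick $L$, *obtain* the label $*$ with the resulting vector.
2. *Guesses.* For each label $b\ne*$, run Lemma B.1 from the starting vector. Begin on joining, and end round $i$ on completing tick $b_i$, treating late messages as absent. Clamp the result coordinatewise to the range of the known starting vectors, and broadcast it. On having $n-f$ results for $b$ that are pairwise within $\delta$, obtain $b$ with one of them.
3. *Merge.* Broadcast the first label obtained, with its vector. Collect labels from $n-f$ processes and broadcast their set. Collect $n-f$ such sets, and join weak agreement on the $k$ labels with their union. Let $\Gamma$ be its output.
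4. *Cut.* For each label in $\Gamma$, take a known vector with which it was obtained. Let $\tau$ be their coordinatewise minimum. Output the cut of $\tau$ at a threshold in $\bigl((|\Gamma|-1)/k,\ |\Gamma|/k\bigr)$ that separates $\tau$ at precision $2\delta$.

For $m\le m_0$, run only steps 1 and 4, with $k=1$ and $\Gamma=\{*\}$. This takes constant time.

*Safety.* Two averages in a tick share at least $n-2f$ of their $n-f$ senders, so each tick at least halves the diameter. Two sets of $n-f$ results for $b$ share a sender. Hence any two vectors obtained with the same label are within $2\delta$. Fix one reference vector for each obtained label.

The set $\Gamma$ is nonempty. Indeed, fix $n-f$ of the sets broadcast in step 3. Some label belongs to at least $(n-f)^2/n>f$ of them. That label is in every input of the recursive call, and so in every output. Moreover, the process knows a vector for each label in $\Gamma$, since the label comes from an input that it knows.

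As $4\delta m<1/k$, Lemma 4.1 applies in step 4. The output is a cut of the minimum $\tau^*_\Gamma$ of the reference vectors for $\Gamma$. Outputs with equal $\Gamma$ are thus nested. If $\Gamma\subsetneq\Gamma'$, then $\tau^*_{\Gamma'}\le\tau^*_\Gamma$ and the threshold for $\Gamma'$ is larger, so these outputs are nested too. Finally, every obtained vector lies coordinatewise in the range of starting vectors known to its holder, and thresholds lie in $(0,1)$. This gives the other two conditions.

*Time.* Let $\kappa(t)$ be the last tick completed by any correct process by time $t\ge0$. By relaying, all correct processes complete tick $\kappa(t)$ by time $t+1$. If $\kappa(t)<L$, they complete the next tick by time $t+2$.

If $\kappa(9h-2)=L$, all correct processes obtain $*$ by time $9h-1$. Otherwise, set $b_i=\kappa(3i-2)+1$ for $1\le i\le3h$. Every correct process completes tick $b_i$ during $(3i-2,3i]$, so $b$ is increasing and is a label.

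In the run for $b$, the correct round-$i$ messages are sent by time $3i-3$. They arrive before any correct process ends round $i$. The run is therefore a synchronous execution in which only the faulty processes misbehave. By Lemma B.1, the correct results are within $h^{-h}\le\delta$. Clamping does not change them, since all correct starting vectors are known by time $1$. All correct processes thus obtain $b$ by time $9h+1$.

It follows that $T(m)\le9h+3+T(k)$ with $k\le\sqrt m$. Since $\log m$ at least halves in each call, the bound follows. ∎

*Proof of Theorem 4.5.* Processes proceed in stages. On entering stage $i$, a process broadcasts the set of indices $j$ whose inputs $x_j$ it knows, and waits for $n-f$ stage-$i$ sets. It then joins the $i$-th instance of weak agreement on $[n]$, with the indices that occur in more than $f$ of those sets.

A process enters stage $i+1$ when it gets an output, and jumps ahead when it learns of a later stage. Hence a process beyond stage $i$ knows $n-f$ stage-$i$ sets and an output of stage $i$. When $p$ first knows an output $O$ that contains $p$, it outputs $\bigsqcup_{j\in O}x_j$ for lattice agreement.

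Inclusion and validity are immediate. For comparability, let $j$ be in an output of stage $i$. Then $j$ occurs in more than $f$ stage-$i$ sets, so every process beyond stage $i$ knows $x_j$. Thus $j$ belongs to all sets, inputs and outputs of later stages. Outputs of the same stage are nested by Lemma B.2.

For the time bound, let $i$ be the latest stage entered by a correct process by time $1$. All sets sent by correct processes in later stages contain all correct indices. Any $n-f$ sets include more than $f$ from correct processes, so every output of a later stage contains all correct indices.

The latest stage among the correct processes advances within time $T(n)+2$. Otherwise all of them would enter it within one time unit, join its instance within another, and finish. So some correct process passes stage $i+1$ by time $2T(n)+5$. All correct processes output one time unit later. ∎

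## C Proof of the Lower Bound

Fix $r$ and $B$ as in Theorem 5.1, and suppose that an $r$-round algorithm exists. The output of a process is a function of its *view*. The initial view is the process's name and input. The view after a round consists of its previous view and the previous views of the processes that reached it in that round.

### C.1 Common Definitions

Let $\ell=r+1$ and $G=\lfloor n/B^\ell\rfloor$. Form $G$ groups of $B^\ell$ processes. We write $p=(g,b)$, where $0\le g<G$ is the group and $b\in\{0,\dots,B-1\}^\ell$ is a sequence of *digits*. The remaining processes have input $\emptyset$ and crash before sending anything. We do not mention them again, except when counting crashes.

For each *level* $0\le t\le\ell$, put
$$w_t=(60B)^{\ell-t},\qquad \eta_t=\frac{(30G)^{-t}}{15G}.$$
Choose a prime $N$ with $5w_0<N\le10w_0$. Let $D=N+2$ and $I=(\ell+1)ND$. Then
$$(I+1)B^{\ell+1}\le2^\ell(N+1)^2B^{\ell+1}\le121B\,30^{-\ell}(60B)^{3\ell}\le(60B)^{3r+4}\le n.$$
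Consequently,
$$G-I\ \ge\ \frac{n}{B^\ell}\Bigl(1-\frac1B\Bigr)\ \ge\ \frac G2.\tag{2}$$

**Points.** Let $E$ be the space of real matrices with rows indexed by $\mathbb Z_N$ and $D$ columns. The map $\sigma$ shifts rows: row $i$ of $\sigma x$ is row $i+1$ of $x$. Let $S\subset E$ consist of the matrices of norm $1$ whose columns all sum to zero. It is a sphere of dimension $D(N-1)-1$.

As $N$ is prime, each orbit of $\sigma$ has $1$ or $N$ points. We may therefore fix a *phase* function $\varphi:E\to\mathbb Z_N$ such that $\varphi(\sigma x)=\varphi(x)+1$ whenever $\sigma x\ne x$.

**Distances.** Define
$$d_t(x,y)=\min_{j\in\mathbb Z}\ \max\Bigl(\frac{|j|}{w_t},\ \frac{\|\sigma^jx-y\|}{\eta_t}\Bigr).$$
Since $\sigma$ is an isometry, $d_t$ is symmetric and satisfies the triangle inequality. Also $d_{t-1}\le d_t/2$. All $d_t$-balls below are closed.

**Grids.** Let $\lfloor y\rfloor_{t,g}$ round each entry of $y$ down to the grid $15\eta_t(g+G\mathbb Z)$. This operation commutes with $\sigma$. The mesh of the grid is $1$ for $t=0$, and $\eta_{t-1}/2$ for $t\ge1$.

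A group $g$ is *regular at $x$* if, at every level $t$, every entry of $x$ is farther than $7\eta_t$ from the grid of $g$. In that case, for $c\le7$,
$$d_t(x,y)\le c\implies\lfloor y\rfloor_{t,g}=\sigma^j\lfloor x\rfloor_{t,g}\ \text{ for some }|j|\le cw_t.\tag{3}$$
A real number is within $7\eta_t$ of at most one multiple of $15\eta_t$. Hence at most $I$ groups are not regular at $x$. The same groups are regular at $x$ and at $\sigma x$.

**Marks.** For $t\ge1$, let $u=15w_t$ and $M=B\lfloor N/(Bu)\rfloor$, which is positive. The level-$t$ *marks* are $0,u,\dots,(M-1)u\in\mathbb Z_N$, and the mark $iu$ has digit $i\bmod B$. Cyclically consecutive marks are at least $u$ apart. Cyclically consecutive marks of the same digit are less than $2Bu=w_{t-1}/2$ apart.

**Roundings.** For $p=(g,b)$ and $t\ge1$, let $z=\lfloor y\rfloor_{t,g}$ and define
$$\rho_{t,p}(y)=\sigma^{-j}z,$$
where $j\ge0$ is least such that $\varphi(z)-j$ is a level-$t$ mark with digit $b_t$. The bounds on the mesh and the marks give
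$$d_{t-1}\bigl(y,\rho_{t,p}(y)\bigr)\le\tfrac12.\tag{4}$$
A process $p$ is *stable at $x$* if, for each $1\le t\le\ell$, the map $\rho_{t,p}$ is constant on the $d_t$-ball of radius $7$ around $x$.

**Lemma C.1.** *A group that is regular at $x$ has at least $(B-1)^\ell$ members stable at $x$. In total, at least $n-f$ processes are stable at $x$.*

*Proof.* Fix a regular group $g$ and a level $t\ge1$, and let $z=\lfloor x\rfloor_{t,g}$. By (3), the points of the ball round to points $\sigma^jz$ with $|j|\le7w_t$. If $\sigma z=z$, then $\rho_{t,p}$ is constant on the ball for every member $p$.

Otherwise, the phases of these points form an arc of $14w_t+1\le15w_t$ residues, which contains at most one mark. Unless such a mark has digit $b_t$, the last mark with digit $b_t$ is the same throughout the arc, and $\rho_{t,p}$ is constant on the ball.

Each level thus excludes at most one value of one digit, which proves the first claim. By (2), the number of stable processes is at least
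$$(G-I)(B-1)^\ell\ge n(1-1/B)^{r+2}\ge n-f.\qquad∎$$

### C.2 From Points to Executions

A process $p$ is *silent for $y$ at level $t\ge1$* if, for some $1\le s\le t$, the map $\rho_{s,p}$ is not constant on the $d_s$-ball around $y$ of radius $6-4\cdot2^{s-t}$.

**Lemma C.2.** *Let $d_t(x,y)\le1$.*

1. *If $p$ is not silent for $y$ at level $t$, then $\rho_{t,p}(y')=\rho_{t,p}(y)$ whenever $d_t(x,y')\le1$.*
2. *If $p$ is silent for $y$ at level $t$, and $t<t'\le\ell$, then $p$ is silent at level $t'$ for every $y'$ with $d_{t'}(x,y')\le1$.*
3. *If $p$ is stable at $x$, then $p$ is not silent for $y$ at level $t$.*

*Proof.* For part 1, the radius for $s=t$ is $2$, and $d_t(y,y')\le2$.

For part 2, it suffices to treat $t'=t+1$, since $x$ itself can serve as the point at intermediate levels. We have $d_t(y,y')\le2$, and so $d_s(y,y')\le2\cdot2^{s-t}$. This is exactly the amount by which the radius grows from level $t$ to level $t+1$. Hence the new ball around $y'$ contains the old ball around $y$.

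For part 3, all radii are below $6$ and $d_s(x,y)\le1$. ∎

We now assign views to points. For $p=(g,b)$, the view $V_0(p,y)$ has input $\{p\}$ if
$$\varphi\bigl(\lfloor y\rfloor_{0,g}\bigr)\in\{-w_0,\dots,w_0\},$$
and input $\emptyset$ otherwise. For $1\le t\le r$, the view $V_t(q,y)$ consists of the previous view $V_{t-1}(q,\rho_{t,q}(y))$, together with $V_{t-1}(p,\rho_{t,p}(y))$ for each $p\ne q$ that is not silent for $y$ at level $t$.

**Lemma C.3.** *For each $x\in S$ there is an execution $\alpha_x$ with at most $f$ crashes and the following properties.*

1. *Each process $p$ starts with the view $V_0(p,c)$ for some $c$ with $d_0(x,c)\le1$.*
2. *If $d_\ell(x,y)\le1$ and $p$ is not silent for $y$ at level $\ell$, then $p$ is correct and has the view $V_r(p,\rho_{\ell,p}(y))$ after round $r$.*

*Proof.* Put $c_\ell(p)=x$ and $c_{t-1}(p)=\rho_{t,p}(c_t(p))$. By (4) and $d_{t-1}\le d_t/2$, downward induction gives $d_t(x,c_t(p))\le1$ for all $t$.

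Process $p$ starts with the view $V_0(p,c_0(p))$. It crashes in the first round $t\le r$, if there is one, such that it is silent for $c_t(q)$ at level $t$ for some $q$. In that round it reaches exactly those $q$ for which it is not silent for $c_t(q)$. By Lemma C.2(3), stable processes never crash. By Lemma C.1, there are at most $f$ crashes in total.

We claim that a process $q$ that survives round $t$ then has the view $V_t(q,c_t(q))$. We argue by induction on $t$. A process $p\ne q$ reaches $q$ in round $t$ exactly when $p$ is not silent for $c_t(q)$ at level $t$. This holds by construction if $p$ did not crash earlier, and by Lemma C.2(2) if it did. When $p$ does reach $q$, its previous view is $V_{t-1}(p,c_{t-1}(p))$, and Lemma C.2(1) gives
$$c_{t-1}(p)=\rho_{t,p}(c_t(p))=\rho_{t,p}(c_t(q)).$$
The previous view of $q$ itself is as required, by the definition of $c_{t-1}(q)$. This proves the claim.

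Finally, let $y$ and $p$ be as in part 2. By Lemma C.2(2), $p$ does not crash. By Lemma C.2(1), $c_r(p)=\rho_{\ell,p}(x)=\rho_{\ell,p}(y)$. ∎

For $y\in S$, consider the outputs on the views $V_r(p,\rho_{\ell,p}(y))$, where $p$ ranges over the processes not silent for $y$ at level $\ell$. These outputs exist, by Lemma C.3 with $x=y$. Let $F(y)$ be the set of groups that have a member in one of them. Say that $y\in S$ is *near* $x$ if $d_\ell(x,y)\le1$.

**Lemma C.4.** *Let $x\in S$.*

1. *The sets $F(y)$, for $y$ near $x$, are nested.*
2. *If $g$ is regular at $x$, there are $i,i'$ such that $g\in F(y)$ for all $y$ near $\sigma^ix$, and $g\notin F(y)$ for all $y$ near $\sigma^{i'}x$.*

*Proof.* By Lemma C.3, each $F(y)$ in part 1 is the set of groups met by a union of correct outputs of the single execution $\alpha_x$. Those outputs are nested, and hence so are their unions.

For part 2, some column of $x$ has an entry $\pm1$ and sums to zero. It therefore has two entries that differ by more than $1$. The level-$0$ grid has mesh $1$, so $z=\lfloor x\rfloor_{0,g}$ is not fixed by $\sigma$.

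Choose $i$ with $\varphi(\sigma^iz)=0$. By (3) and Lemma C.3(1), every member $p$ of $g$ has input $\{p\}$ in $\alpha_{\sigma^ix}$. Some member is stable at $\sigma^ix$, by Lemma C.1, and it is not silent at level $\ell$ for any $y$ near that point. Inclusion gives $g\in F(y)$.

Now let $i'=i+2w_0+1$. In $\alpha_{\sigma^{i'}x}$, the phases that determine the inputs of $g$ lie in $\{w_0+1,\dots,3w_0+1\}$. As $N>4w_0+1$, all members of $g$ have input $\emptyset$. Validity gives $g\notin F(y)$ for $y$ near $\sigma^{i'}x$. ∎

### C.3 A Cycle without Oscillation

We use Dold's theorem ([11]; see [20, Section 6.2]) in the following form. *If a nontrivial finite group acts freely on spheres $S^a$ and $S^b$ with $a>b$, then there is no continuous equivariant map $S^a\to S^b$.*

**Lemma C.5.** *Every continuous map $H:S\to\mathbb R^{N+1}$ is constant on some orbit of $\sigma$.*

*Proof.* Suppose not. For $x\in S$, form the matrix whose row $i$ is $H(\sigma^ix)$ minus the mean of $H$ over the orbit of $x$. This matrix is nonzero, and its $N+1$ columns sum to zero. Dividing by its norm gives a continuous map from $S$ to a sphere of dimension $(N+1)(N-1)-1$, and the map commutes with shifting rows.

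Shifting acts freely on both spheres, because $N$ is prime and a constant column with sum zero vanishes. The sphere $S$ has the larger dimension, as $D=N+2$. This contradicts Dold's theorem. ∎

*Proof of Theorem 5.1.* Choose a finite set $A\subset S$ such that the open norm balls of radius $\eta_\ell$ around its points cover $S$. For $x\in S$, let $\mu_x$ be the probability distribution on $A$ that gives $a$ a weight proportional to $\max(0,\eta_\ell-\|x-a\|)$. It depends continuously on $x$. Points in the support of $\mu_x$ are near $x$. Since $w_\ell=1$, so are points in the support of $\mu_{\sigma x}$.

Define the *class* of $a\in A$ to be $\lfloor N|F(a)|/G\rfloor\in\{0,\dots,N\}$. Let $H(x)\in\mathbb R^{N+1}$ be the distribution of the class under $\mu_x$. By Lemma C.5, we can fix $x$ such that $H(\sigma^ix)$ is the same for all $i\in\mathbb Z_N$. Let $P_i(g)$ be the probability that $g\in F(a)$ when $a$ is drawn from $\mu_{\sigma^ix}$.

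The distributions $\mu_{\sigma^ix}$ and $\mu_{\sigma^{i+1}x}$ induce the same distribution on classes. We can therefore couple them so that the two points $a,a'$ always have the same class. Both points are near $\sigma^ix$, so $F(a)$ and $F(a')$ are nested by Lemma C.4(1). Their sizes differ by less than $G/N$, so they differ in fewer than $G/N$ groups. Taking expectations and summing around the cycle gives
$$\sum_{i\in\mathbb Z_N}\ \sum_g\ \bigl|P_i(g)-P_{i+1}(g)\bigr|<G.$$

On the other hand, by Lemma C.4(2), $P_i(g)$ takes both values $0$ and $1$ for each group $g$ that is regular at $x$. Each such group contributes at least $2$ to the sum, and by (2) there are at least $G/2$ of them. The sum is thus at least $G$, a contradiction. ∎

## D Lower Bounds for Other Settings

We prove each part of Corollary 5.3 by constructing a synchronous crash-tolerant algorithm for the binary instances, to which Theorem 5.2 applies.

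**Snapshots.** A process with input $\{p\}$ performs an update. Every process then scans, and outputs the set of processes whose updates it sees. Linearizability gives inclusion, validity and comparability. Each process performs at most two operations.

**Byzantine failures.** We may take the infinite set to consist of pairs $(p,a)$ with $a\in\mathbb N$. Choose tags $a_p\in\{1,\dots,U\}$ independently and uniformly. Process $p$ runs the Byzantine algorithm on $\{(p,a_p)\}$ if its binary input is $\{p\}$, and on $\{(p,0)\}$ otherwise. It outputs the set of all $q$ such that $(q,a_q)$ is in the result.

Inclusion and comparability are preserved. To check validity, fix the binary inputs, the crash pattern, and a process $q$ with input $\emptyset$. The run of the Byzantine algorithm does not depend on $a_q$, and each correct result has at most $2n$ elements. So $(q,a_q)$ occurs in a correct result with probability at most $2n^2/U$. There are finitely many such cases. For large $U$, some fixed choice of tags therefore satisfies validity in all of them.

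**Asynchronous time.** Give every delivered message a delay of exactly one time unit. An algorithm that takes time $T$ then becomes a synchronous algorithm with $\lfloor T\rfloor$ rounds.

**Collects.** We simulate one operation per process in each slot of two synchronous rounds, tolerating $n-1$ crashes. In both rounds, every process broadcasts the latest write it knows to each register. A write is issued at the start of its slot. A collect returns what the process knows after the first round. An operation completes if its process survives the slot.

The value read from a register was issued no later than the reader's slot. It is at least as recent as any write completed, or any value returned, in an earlier slot. Each register is therefore regular and has no new-old inversions, so it is atomic [19]. By locality of linearizability [18], the run is a shared-memory execution in which each collect reads the registers in some order.

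An algorithm with at most $c$ operations per process thus gives a $2c$-round algorithm. Since $R(n,n-1)=\log_3n$, we conclude that $c>(\log_3n)/84$. ∎
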